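\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bfB}{\mathbf B}
\newcommand{\bfC}{\mathbf C}
\newcommand{\bfG}{\mathbf G}
\newcommand{\bfH}{\mathbf H}
\newcommand{\bfL}{\mathbf L}
\newcommand{\bfN}{\mathbf N}
\newcommand{\bfT}{\mathbf T}
\newcommand{\bfU}{\mathbf U}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mG}{\mathcal G}
\newcommand{\mH}{\mathcal H}
\newcommand{\mI}{\mathcal I}
\newcommand{\mO}{\mathcal O}
\newcommand{\mZ}{\mathcal Z}
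\newcommand{\frm}{\mathfrak m}
\newcommand{\frn}{\mathfrak n}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\cInd}{\textup{c-Ind}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Principal series blocks and unramified base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bfG$ be a split reductive group over a local field $F$ with residue field $\bF_q$, and let $\ell$ be an odd prime dividing $q-1$. We prove that the $\ell$-adic block of the trivial representation of $\bfG(F)$, in the category of finite length representations, does not change under unramified extensions of degree prime to $\ell$. The same holds for the principal block of $\bfG(\bF_q)$. The prime $\ell$ may divide the order of the Weyl group, and it may be bad if the residue characteristic is good.
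\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\bfG$ be a split connected reductive group, and let $F$ be a non-archimedean local field with residue field $\bF_q$ of characteristic $p$. One would like to know how much of $F$ is remembered by the depth zero representations of $\bfG(F)$ with $\ell$-adic coefficients. Extending work of Bando \cite{Ban23}, Yun and Zhu \cite{YZ25} showed that the affine Hecke category, together with its Frobenius automorphism, remembers at most the residue field.

The categorical local Langlands conjecture \cite{FS21,Zhu25} predicts that less is remembered. Suppose that $q\equiv 1 \bmod \ell$. Deformations of the trivial mod $\ell$ parameter involve only the maximal pro-$\ell$ quotient of the Galois group of $F$. This quotient does not change under an unramified extension $F'/F$ of degree $a$ prime to $\ell$. So near the trivial representation, base change from $\bfG(F)$ to $\bfG(F')$ should be an \emph{equivalence of categories}, respecting all extensions and congruences. (A related prediction, for fields with isomorphic absolute Galois groups, is made in \cite{Jo26}.) A comparison of Hecke categories does not give this, because passing to $F'$ replaces the Frobenius by its $a$-th power.

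There is a parallel question for the finite groups $\bfG(\bF_q)$ and $\bfG(\bF_{q^a})$. Their $\ell$-fusion systems are equivalent by a theorem of Broto, M{\o}ller and Oliver \cite{BMO12}, and one expects their principal blocks to be Morita equivalent. When $\ell$ divides $q-1$ but not the order of the Weyl group, this follows from Puig's description of the source algebras \cite{Pu90}. Some groups of rank two have been treated at $\ell=3$, see \cite{Ku00,UN03}.

In this paper we prove both predictions, by a method that is uniform in the type of $\bfG$ and does not use a spectral description of either side. Fix a split maximal torus $\bfT$ and a Borel subgroup $\bfB=\bfT\bfU$. Let $X$ be the cocharacter lattice of $\bfT$, $\bfN$ its normalizer and $W$ the Weyl group. Throughout we assume:
\begin{equation}\label{eq: hyp}
\ell \text{ is an odd prime dividing } q-1, \text{ and at least one of } \ell,\ p \text{ is good for } \bfG.
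\end{equation}
The last condition is automatic for classical groups, and whenever $\ell\geq 7$ or $p\geq 7$.

Let $k=\ov\bF_\ell$ and let $\La$ be its ring of Witt vectors. We view $\nu\in\Hom(X,k^\times)$ as an unramified character of $\bfT(F)$, and put $I(\nu)=\Ind_{\bfB(F)}^{\bfG(F)}\nu$. Let
\[
\Rep_\nu(\bfG(F))
\]
be the category of smooth $\La[\bfG(F)]$-modules of finite length whose composition factors occur in $\bigoplus_{w\in W}I(w\nu)$. It is a direct factor of the category of all $\ell$-power torsion representations of finite length (Lemma \ref{lem: Rep nu}). It may contain cuspidal representations. Our main result is the following.

\begin{thm}\label{thm: main}
Let $F'/F$ be an unramified extension whose degree $a$ is prime to $\ell$ and to the order of $\nu$. There is a $\La$-linear equivalence
\[
\Rep_\nu(\bfG(F))\cong \Rep_{\nu^a}(\bfG(F')),
\]
which matches the trivial representations when $\nu=1$. Up to equivalence, $\Rep_1(\bfG(F))$ depends on $F$ only through $p$ and the $\ell$-adic valuation of $q-1$.
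\end{thm}

The first step is the finite case. Write $G=\bfG(\bF_q)$ and $G'=\bfG(\bF_{q^a})$.

\begin{thm}\label{thm: finite}
Let $a$ be prime to $\ell$. A direct summand $M$ of the $(G',G)$-bimodule $\bZ_\ell G'$ induces a Morita equivalence between the principal blocks of $\bZ_\ell G$ and $\bZ_\ell G'$.
\end{thm}

We realize $F'$ and $F$ as the completions of $\bF_q(u)$ at a place of degree $a$ and at infinity. Automorphic forms with tame level at these two places form a bimodule. After localizing at an Eisenstein maximal ideal, the global parameters of V.~Lafforgue have the same image on the two inertia groups. We show that this forces every indecomposable summand of the bimodule to be visible on the fixed points of the $\ell$-part of the split torus. On these fixed points the theorem reduces to the case of $\bfT$. The use of such fixed points for Hecke operators comes from \cite{TV16,Ve19}. The bimodule $M$ is a Scott module, as in \cite{KL20}.

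\begin{rem}
\begin{enumerate}
\item The two equivalences are compatible with taking invariants under the first congruence subgroup; see \eqref{eq: types}. By passage to the limit, Theorem \ref{thm: main} extends to admissible $\ell$-adic lattices, so it preserves decomposition numbers.
\item We do not reach the full prediction. One expects similar equivalences for all $\ell\neq p$ and all unipotent blocks, whenever two residue cardinalities generate the same closed subgroup of $\bZ_\ell^\times$. Our argument needs $\ell\mid q-1$ in an essential way, and it does not compare different primes $p$. The goodness condition in \eqref{eq: hyp} is used only to quote a theorem of Asai in Lemma \ref{lem: cuspidal}.
\end{enumerate}
\end{rem}

\section{Permutation bimodules}

From now on $a>1$ is prime to $\ell$. We write $T=\bfT(\bF_q)$, $T'=\bfT(\bF_{q^a})$, and similarly for other groups. The groups $T$ and $T'$ have the same Sylow $\ell$-subgroup, which we call $S$. Since $\ell$ is odd, no root is trivial on $S$ and $W$ acts faithfully on $S$. Hence $C_\bfG(S)=\bfT$. For a subgroup $Q\subset S$, the group $C_\bfG(Q)^\circ$ is split reductive with maximal torus $\bfT$, and satisfies \eqref{eq: hyp}. The component group of $C_\bfG(Q)$ is an $\ell$-group \cite{St75}. Frobenius acts trivially on it, as it is a subquotient of $W$.

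The idempotent of the principal block of any finite group is denoted by $b$.

\subsection{Brauer quotients}
An \emph{$\ell$-permutation module} for a finite group, over $\La$ or $k$, is a possibly infinite direct sum of finitely generated summands of permutation modules. For an $\ell$-subgroup $Q$, the Brauer quotient $V(Q)$ is the quotient of $V^Q$ by $\ell V^Q$ and by the traces from proper subgroups of $Q$. We write $\Br:V^Q\to V(Q)$ for the projection. We use the following facts from \cite{Br85}.
\begin{itemize}
\item $\La[Y](Q)=k[Y^Q]$, and $V(Q_1)=V(Q)(Q_1)$ if $Q$ is normal in $Q_1$.
\item If $V$ is indecomposable, then $V(Q)\ne0$ if and only if $Q$ lies in a vertex of $V$. In general, the summands of $V$ with vertex $Q$ correspond to the projective $k[N(Q)/Q]$-summands of $V(Q)$.
\item $\ell$-permutation modules over $k$, and maps between them, lift to $\La$.
\end{itemize}
We also use Brauer's third main theorem: $\Br(b)$ is the principal block idempotent of the centralizer of $Q$.

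\begin{lem}\label{lem: Brauer}
Let $V,V'$ be $\ell$-permutation modules over $k$.
\begin{enumerate}
\item Let $\mathcal Q$ be a set of $\ell$-subgroups. Suppose that every indecomposable summand of $V\oplus V'$ has nonzero Brauer quotient at some $Q\in\mathcal Q$. Then a map $V\to V'$ is bijective if $V(Q)\to V'(Q)$ is bijective for all $Q\in\mathcal Q$.
\item Let a commutative ring $R$ act on $V$ by endomorphisms, and let $R'$ be a flat $R$-algebra. Then $V\otimes_RR'$ is an $\ell$-permutation module with Brauer quotients $V(Q)\otimes_RR'$. If $t\in R$ is invertible in $R'$, the identity of each indecomposable summand of $V\otimes_R R'$ factors through $t:V^m\to V^m$ for some $m$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Every subgroup of an $\ell$-group is subnormal. So the map is bijective on the Brauer quotients at all vertices that occur. It is therefore bijective on the multiplicity space of each indecomposable module. There are finitely many indecomposable $\ell$-permutation modules, so the radical of their category is nilpotent, and the map is bijective.

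(2) By Lazard's theorem, $V\otimes_RR'$ is a filtered colimit of modules $V^m$. The $\ell$-permutation modules correspond to the projective modules over a finite dimensional algebra, so they are closed under filtered colimits. Brauer quotients commute with such colimits. The inclusion of a finite dimensional summand factors through some $V^m$. Follow this map by $t$, the map to $V\otimes_RR'$, the inverse of $t$, and the projection.
\end{proof}

\subsection{The principal block}
Let $\bfL$ be a split Levi subgroup of $\bfG$ and $\lambda$ a cuspidal unipotent character of $L$. One says that $\lambda$ has \emph{central defect} if $\lambda(1)_\ell=|L/Z(L)|_\ell$. Under \eqref{eq: hyp}, Enguehard's theorem \cite[Th\'eor\`eme A]{En00} (see also \cite{KM15}) says that all constituents of $R_L^G\lambda$ lie in one block, and that non-conjugate pairs $(L,\lambda)$ of central defect give different blocks. The pair $(T,1)$ gives the principal block.

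\begin{lem}\label{lem: cuspidal}
Let $\Psi$ be the character of a projective $\La L$-module. If all unipotent constituents of $\Psi$ are cuspidal, then they all have central defect.
\end{lem}
\begin{proof}
Take coinvariants under $Z(L)$ and induce to $\bfL_{\mathrm{ad}}(\bF_q)$. This preserves projectivity and the multiplicities of unipotent characters. Next take the multiplicity space of a fixed unipotent character of all simple factors but one. We are reduced to the case where $\bfL$ is simple and adjoint, and $\Psi$ is a character vanishing on $\ell$-singular elements. We must show that its unipotent constituents have defect zero.

We use Lusztig's classification, as tabulated in \cite[\S\S13.6--13.9]{Ca85}. For a cuspidal unipotent character $\lambda$ in classical type, $|L|/\lambda(1)$ is a product of factors $2$, $q$ and $q^h+1$, so it is prime to $\ell$. In types $G_2,F_4,E_6,E_7,E_8$ the cuspidal unipotent characters lie in one family, whose group $\mathfrak S$ is the symmetric group on $3,4,3,2,5$ letters respectively. The members of the family are labelled by pairs $(x,\phi)$, with $x\in\mathfrak S$ and $\phi$ an irreducible character of the centralizer $Z(x)$. For a cuspidal member the tables show:
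\begin{enumerate}
\item it has defect zero unless $\ell$ divides $|Z(x)|$;
\item $\phi$ is linear, and for $y\in Z(x)$ of order $\ell$ we have $\phi(y)\neq1$ exactly when $x$ is $\ell$-singular.
\end{enumerate}
So we may assume that $\ell$ divides $|\mathfrak S|$. Then $\ell$ is bad and $p$ is good.

Consider the twisting operator on class functions, induced by $h^{-1}\mathrm{Fr}(h)\mapsto \mathrm{Fr}(h)h^{-1}$. It is unitary. Its $n$-th power sends the class of $g$ to the class of $hgh^{-1}$, where $h^{-1}\mathrm{Fr}(h)=g^n$. Hence a power of it with exponent prime to $\ell$ fixes $\Psi$. By Asai's theorem \cite{As84}, the almost character $R_{(y,\tau)}$ is an eigenfunction of the twisting operator with eigenvalue $(\tau(y)/\tau(1))^{\pm1}$. Thus $\Psi$ is orthogonal to $R_{(y,\tau)}$ whenever $y$ has order $\ell$ and $y\notin\ker\tau$.

Let $m_{x,\phi}\ge0$ be the multiplicity of $(x,\phi)$ in $\Psi$. For commuting $x,y$ put $c(x,y)=\sum_\phi m_{x,\phi}\phi(y)$. By the formula for the Fourier matrix, the orthogonality reads
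\[
\sum_{x\in Z(y)}c(x,y)\ov{\tau(x)}=0 .
\]
So for $y$ of order $\ell$, the class function $c(-,y)$ on $Z(y)$ is invariant under multiplication by $y$. Let $x\in Z(y)$ be $\ell$-regular. Then $c(xy,y^j)=c(x,y^j)$ for $0<j<\ell$. Summing over $j$ and using (2), we get
\[
-\sum_\phi m_{xy,\phi}=(\ell-1)\sum_\phi m_{x,\phi}.
\]
Both sides must vanish. As $\ell^2\nmid|\mathfrak S|$, every element whose centralizer has order divisible by $\ell$ is of the form $x$ or $xy$. We conclude by (1).
\end{proof}

\begin{prop}\label{prop: principal}
A simple $kG$-module lies in the principal block if and only if it is a composition factor of $k[G/B]$. In particular, Harish-Chandra induction and restriction preserve principal blocks.
\end{prop}
\begin{proof}
The module $k[G/B]$ lies in the principal block by Enguehard's theorem. Conversely, let $\Psi\neq 0$ be a projective character in the principal block. We must show that $\Psi$ has a constituent in common with $R_T^G1$.

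The regular character is a linear combination of Deligne--Lusztig characters. So $\langle\Psi,R_{T_w}^G\theta\rangle\ne0$ for some maximal torus $T_w$ and character $\theta$. By \cite{BM89}, the order of $\theta$ is a power of $\ell$. Then $R_{T_w}^G\theta$ and $R_{T_w}^G1$ agree on $\ell$-regular elements, so $\Psi$ has a unipotent constituent.

Choose $\bfL$ minimal such that the Harish-Chandra restriction of $\Psi$ to $L$ has a unipotent constituent $\lambda$. By Lemma \ref{lem: cuspidal}, $\lambda$ is cuspidal of central defect. Since $R_L^G\lambda$ meets the principal block, Enguehard's theorem gives $(L,\lambda)=(T,1)$. The last assertion follows from transitivity and the Mackey formula.
\end{proof}

\subsection{Adapted bimodules}
For $i=1,2$, let $G_i$ be the group of $\bF_q$- or $\bF_{q^a}$-points of a split reductive group with maximal torus $\bfT$, satisfying \eqref{eq: hyp}. Let $B_i=T_iU_i$ be a Borel subgroup. For $Q\subset S$ and an injective homomorphism $\varphi:Q\to G_2$, let $\De(Q,\varphi)\subset G_1\times G_2$ be the graph of $\varphi$.

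We call an $\ell$-permutation $(G_1,G_2)$-bimodule $Z$ over $\La$ \emph{adapted} if:
\begin{enumerate}
\item[(A1)] on each side, $Z$ is projective and lies in the principal block;
\item[(A2)] if $Q\subset S$ and $Z(\De(Q,\varphi))\neq0$, then $\varphi(Q)$ is $G_2$-conjugate to a subgroup of $S$;
\item[(A3)] $T_2$ acts trivially on the $(B_1\times U_2)$-invariants of $Z[1/\ell]$.
\end{enumerate}
These conditions pass to direct summands. A bimodule over $k$ is adapted if it is the reduction of an adapted bimodule.

\begin{prop}\label{prop: detect}
A map of adapted bimodules over $k$ is bijective if it is bijective on the Brauer quotients at all subgroups $\De(S,\varphi)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem: Brauer}(1), it suffices to show that an indecomposable adapted bimodule $Z$ over $\La$ has $Z(\De(S,\varphi))\neq0$ for some $\varphi$.

By (A1) and Proposition \ref{prop: principal}, $\Hom_{G_1}(Z,k[G_1/B_1])\neq0$. So the $G_2$-module $\La\otimes_{\La B_1}Z$ is nonzero. Let $V$ be an indecomposable summand of it. Now $Z$ is a summand of the permutation module on the cosets of a vertex. Hence $V$ is a summand of a permutation module whose point stabilizers are conjugate to groups $\varphi(Q)$, with $Q\subset S$ and $Z(\De(Q,\varphi))\ne0$. By (A2), $V$ has a vertex $Q_0\subset S$, and $|Q_0|\le|Q|$ for one of these $Q$. So it is enough to prove $Q_0=S$.

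Let $H\subset G_2$ be the group of rational points of the connected centralizer of $Q_0$. Then $V(Q_0)$ is a nonzero projective $k[H/Q_0]$-module, and it lies in the principal block of $H$. By Proposition \ref{prop: principal} for $H$, it admits a nonzero map to the $k[H/Q_0]$-module $k[H/(B_2\cap H)]$. Therefore $V(Q_0)^{U_2\cap H}$ is nonzero. It is a direct summand of $V(Q_0)$ as a $T_2$-module, so it is projective over $k[T_2/Q_0]$.

The map $\Br$ takes the averaging idempotent of $U_2$ to that of $U_2\cap H$. Hence
\[
V(Q_0)^{U_2\cap H}=V^{U_2}(Q_0).
\]
By (A3), $T_2$ acts trivially on the right hand side. So $T_2/Q_0$ has order prime to $\ell$, that is, $Q_0=S$.
\end{proof}

\section{Automorphic forms on the projective line}

\subsection{The bimodule}\label{ss: bimodule}
Let $K=\bF_q(u)$, with adeles $\bA$. Fix a monic irreducible polynomial $f\in\bF_q[u]$ of degree $a$. Until \S\ref{ss: general}, $F$ and $F'$ are the completions of $K$ at $\infty$ and at $f$. Put
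\[
R=\bF_q[u,f^{-1}],\qquad \Ga=\bfG(R),\qquad \mG=\bfG(F),\qquad \mG'=\bfG(F').
\]
For a point $x$ of the apartment $X\otimes\bR$, let $P_x\subset\mG$ be the parahoric subgroup, $P_x^+$ its pro-$p$ radical and $G_x=P_x/P_x^+$. We use primes for the same objects in $\mG'$. Let
\[
Y(x,y)=P_x'^{+}\backslash\,\mG'\times^{\Ga}\mG\,/P_y^+,\qquad \mA(x,y)=\La[Y(x,y)],
\]
where $[g'\gamma,g]=[g',\gamma g]$ for $\gamma\in\Ga$. Then $\mA(x,y)$ is a $(G'_x,G_y)$-bimodule. The Hecke algebras of $\mG'$ and $\mG$ act on the family of all $\mA(x,y)$, on the left and on the right. We identify $[g]\in P_x^+\backslash\mG/P_y^+$ with the invariant probability measure on the double coset, and put
\[
\mH(x,y)=b\,\La[P_x^+\backslash\mG/P_y^+]\,b .
\]
We define $\mH'(x,y)$ in the same way.

Since $R$ is a principal ideal domain, $[g',g]\mapsto (g'^{-1},g)$ identifies $Y(x,y)$ with $\bfG(K)\backslash\bfG(\bA)/J$, where $J=P_x'^+P_y^+\prod_{v\neq f,\infty}\bfG(\mO_v)$. So the algebra $\bT$ acts on $\mA(x,y)$, where $\bT$ is the tensor product over $v\ne f,\infty$ of the spherical Hecke algebras with coefficients in $\bZ_\ell$. We normalize the Satake isomorphisms by the square root of $q$ in $1+\ell\bZ_\ell$. For $\nu\in\Hom(X,k^\times)$, let $\frm_\nu$ be the kernel of the character $\bT\to k$ whose Satake parameter at $v$ is $\nu^{\deg v}$.

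\subsection{Fixed points}

\begin{lem}\label{lem: conj}
Let $Q\subset S$.
\begin{enumerate}
\item A homomorphism $j:Q\to\Ga$ which is $\mG'$-conjugate to the inclusion is $\Ga$-conjugate to it.
\item A homomorphism $Q\to G$ which is $G'$-conjugate to the inclusion is $G$-conjugate to it.
\item If $g\in\mG$ and $g^{-1}Qg\subset P_y$, then $g\in C_\bfG(Q)^\circ(F)\,\bfN(F)\,P_y$. The same holds in $\mG'$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\bfC=C_\bfG(Q)$.

(1) As $|Q|$ is prime to $p$, the orbit of the inclusion is open and closed in the scheme $\Hom(Q,\bfG)$. So the elements conjugating the inclusion to $j$ form a $\bfC$-torsor on $\Spec R$. It is trivial over $F'$, so it extends to a torsor on $\Spec\bF_q[u]$ which is trivial at $f$.

The associated $\pi_0(\bfC)$-torsor is a Galois cover of the affine line of $\ell$-power degree. Hence it comes from $\bF_q$, and is given by an element $c\in\pi_0(\bfC)$. Triviality at $f$ gives $c^a=1$, so $c=1$. The torsor therefore reduces to $\bfC^\circ$. A torsor under a connected reductive group on the affine line over a finite field is trivial, by \cite{RR84} and Lang's theorem.

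(2) Apply (1), and evaluate the conjugating element at $u=0$.

(3) The fixed points of $Q$ in the extended building of $\mG$ form the building of $\bfC^\circ(F)$ \cite{PY02}. So an element of $\bfC^\circ(F)$ moves $gy$ into the apartment of $\bfT$. An element of $\mG$ that sends $y$ into this apartment lies in $\bfN(F)P_y$.
\end{proof}

Let $\ov T=S\times X$ be the quotient of $\bfT(F)$ by its largest compact subgroup of pro-order prime to $\ell$. Define $\ov T'$ likewise for $F'$. The map from $\bfT(R)=T\times f^X$ to $\ov T'$ is surjective, and its kernel maps trivially to $\ov T$. We obtain a homomorphism
\[
\eta:\ov T'\to\ov T,
\]
which is the identity on $S$ and multiplication by $-a$ on $X$. For $w\in W$ choose a lift $\dot w\in\bfN(\bF_q)$, and put $\De_w=\{(s,w^{-1}sw):s\in S\}$.

\begin{lem}\label{lem: fixed}
The bimodules $\mH(x,y)$ and $b\mA(x,y)b$ satisfy \textup{(A1)} and \textup{(A2)}. Their Brauer quotients at $\De(S,\varphi)$ vanish unless $\De(S,\varphi)$ is conjugate to some $\De_w$. Moreover
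\[
\mH(x,y)(\De_w)\cong k[\ov T]\cong (b\mA(x,y)b)(\De_w),
\]
where $\tau\in\ov T$ corresponds to $[\tau\dot w]$ on the left and to $[1,\tau\dot w]$ on the right. For $\tau'\in \ov T'$, the class of $[\tau',\tau\dot w]$ corresponds to $\eta(\tau')\tau$.
\end{lem}
\begin{proof}
The stabilizer of $[g',g]$ in $G'_x\times G_y$ is the image of the finite group $\Ga\cap g'^{-1}P'_xg'\cap gP_yg^{-1}$. This group maps to each factor with kernel a $p$-group. That gives (A1).

If $\De(Q,\varphi)$ fixes $[g',g]$, it lifts to a homomorphism $j$ from $Q$ to this finite group. The lift is unique up to conjugation by the kernel. By the Schur--Zassenhaus theorem we can change $g'$ in its coset so that $g'j(s)g'^{-1}=s$ for $s\in Q$. By Lemma \ref{lem: conj}(1) we may then assume that $j$ is the inclusion. Now $g'$ centralizes $Q$, and $g^{-1}sg\in P_y$ lifts $\varphi(s)$. By Lemma \ref{lem: conj}(3), $\varphi$ is $G_y$-conjugate to $s\mapsto w^{-1}sw$ for some $w$. This proves (A2) and the vanishing.

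For $\De_w$ we get $g'\in\bfT(F')$. After changing $g$ in its coset, we also get $g\in\bfT(F)\dot w$. By the uniqueness of $j$, two such pairs define the same point only if they differ by $\bfT(R)$, modulo the pro-$p$ radicals of the two tori. Finally, $\Br(b)$ takes coinvariants under the prime-to-$\ell$ parts of $T'$ and $T$. This gives the assertions on $b\mA(x,y)b$.

For $\mH(x,y)$, note that $P_x^+gP_y^+/P_y^+$ has $p$-power cardinality. If $\De(Q,\varphi)$ preserves this set, it has a fixed point in it, and the fixed points form one orbit of the centralizer of $Q$ in $P_x^+$. The same argument now applies.
\end{proof}

Convolution induces the obvious product on these Brauer quotients. Indeed, let $g',g,h$ normalize $\bfT$. The product of $[g',g]\in Y(x,y)$ with $[h]\in P_y^+\backslash\mG/P_z^+$ is an average over the set $P_y^+hP_z^+/P_z^+$. This set has $q$-power cardinality, and $h$ is its only fixed point under the relevant graph of $S$. Hence
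\begin{equation}\label{eq: conv}
\Br([g',g]\cdot[h])=[g',gh].
\end{equation}
The analogous formula holds for the left action.

In the same way, a spherical function $h$ at $v$ acts on $k[\ov T]=(b\mA(x,y)b)(\De_w)$ through its restriction to $\bfT(K_v)$. The group $S$ fixes only the base point of $\bfU(K_v)/\bfU(\mO_v)$, so this restriction is the Satake transform of $h$ modulo $\ell$. Using the monic generator of $v$, we see that $\lambda\in X=\bfT(K_v)/\bfT(\mO_v)$ acts by an element of $\ov T$ whose image in $X$ is $\pm\deg(v)\lambda$. We conclude:
\begin{equation}\label{eq: unit}
\text{each } t\in\bT\smallsetminus(\frm_\nu\cup\frm_{\nu^{-1}})\text{ acts by an element of }k[\ov T]\text{ which vanishes at no point of }W\nu .
\end{equation}

\subsection{Eisenstein localization}
Genestier and Lafforgue \cite[Th\'eor\`eme 0.1]{GL17} attach a semisimple parameter to each irreducible $\ov\bQ_\ell$-representation of a split reductive group over a local function field. The construction is compatible with parabolic induction, with twists by characters, and with class field theory. A cuspidal automorphic representation with central character of finite order has a global parameter compatible with the Satake isomorphism \cite{La18}. The semisimplified restriction of the global parameter at any place is the parameter of the local component.

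Call an irreducible representation \emph{neutral} if its parameter is trivial on inertia. Call an irreducible character $\chi'\boxtimes\chi$ of $G'_x\times G_y$ \emph{balanced} if it occurs in $\pi'^{P_x'^+}\boxtimes\pi^{P_y^+}$, for irreducible representations $\pi'$ of $\mG'$ and $\pi$ of $\mG$ which are both neutral or both non-neutral. We need two consequences of the theory of depth zero types \cite{MP96}.
\begin{enumerate}
\item[(N1)] If $\pi^{P_y^+}$ contains a constituent of $R_T^{G_y}\theta$, then $\pi$ is neutral if and only if $\theta=1$. Indeed, $\pi$ occurs in a principal series induced from an extension of $\theta$.
\item[(N2)] The representations $\pi$ for which $\pi^{P_0^+}$ contains a given irreducible character of $G$ are either all neutral or all non-neutral. Indeed, they have the same supercuspidal support up to unramified twist.
\end{enumerate}
By (N1), a bimodule all of whose constituents are balanced satisfies (A3).

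\begin{prop}\label{prop: global}
Let $\Xi\subset\Hom(X,k^\times)$ be a finite set of elements of order prime to $a$. There is $t\in\bT$, lying in no $\frm_\nu$ with $\nu\in\Xi$, such that all constituents of $t\mA(x,y)[1/\ell]$ are balanced.
\end{prop}
\begin{proof}
Let $e\in\ov\bQ_\ell[G'_x\times G_y]$ be the sum of the central idempotents of the characters that are not balanced. We want $te$ to act by zero. By the density of pseudo-Eisenstein series \cite[II.1]{MW95}, it suffices that $te$ kill the $J$-fixed vectors of $\Ind(\sigma\otimes\xi)$. Here $\sigma$ runs over the cuspidal automorphic representations of standard Levi subgroups $\bfL$, including $\bfG$, and $\xi$ runs over the characters of the lattice $X_\bfL=\bfL(\bA)/\bfL(\bA)^1$. At level $J$ only finitely many $\sigma$ are needed, and we may take their central characters to have finite order.

If $\sigma_f$ and $\sigma_\infty$ are both neutral or both non-neutral, then $e$ already acts by zero. Consider one of the remaining $\sigma$. The algebra $\bT$ acts on the family $\Ind(\sigma\otimes\xi)^J$ through a homomorphism
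\[
s_\sigma:\bT\to\mO_E[X_\bfL],
\]
where $E$ is a finite extension of $\bQ_\ell$. The target is finite over the image of the spherical Hecke algebra at any one place. We claim that $\ker s_\sigma\not\subset\frm_\nu$ for $\nu\in\Xi$. Granting this, prime avoidance gives the required $t$ in the product of the ideals $\ker s_\sigma$.

Suppose that $\ker s_\sigma\subset\frm_\nu$. Then the character $\bT\to k$ extends to $\mO_E[X_\bfL]$. After twisting $\sigma$ by some $\xi$ of finite order, its Satake parameter at each $v$ reduces to the class of $\nu^{\deg v}$. Let
\[
\rho:\pi_1(\Spec R)\to\wh\bfL(\ov\bQ_\ell)\subset\wh\bfG(\ov\bQ_\ell)
\]
be a global parameter of $\sigma$, and let $m$ be the order of $\nu$. By the Chebotarev theorem, every element of $\pi_1(\Spec R\otimes\bF_{q^m})$ has unipotent reduction in a faithful representation of $\wh\bfG$. So the image of this group is pro-$\ell$.

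Let $D$ be the image of the geometric fundamental group. The Frattini quotient of $D$ is a quotient of
\[
H_1(\Spec R\otimes\ov\bF_q,\bF_\ell)=\bigoplus_{f(c)=0}\mu_\ell .
\]
The Frobenius of $\bF_{q^m}$ permutes the summands by an $a$-cycle and acts trivially on $\mu_\ell$. On the Frattini quotient of $D$ it therefore has order dividing $a$. It also has $\ell$-power order there, so it acts trivially. Thus the Frattini quotient is a quotient of the coinvariants, which are one copy of $\mu_\ell$.

The inertia group at $f$ surjects onto these coinvariants. So does the inertia group at $\infty$, since its generator maps to $-a$ times a generator. Hence both inertia groups have image $D$. It follows that each of $\sigma_f$ and $\sigma_\infty$ is neutral if and only if $D$ is unipotent. This contradicts the choice of $\sigma$.
\end{proof}

\section{Proof of the theorems}

\subsection{Finite groups}\label{ss: finite}
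We first prove Theorem \ref{thm: finite}. Let $\varepsilon$ denote the sum of the coefficients, on any permutation module.

Take $x=y=0$, and let $t$ be given by Proposition \ref{prop: global} for $\Xi=\{1\}$. The vector $v=t[1,1]$ is invariant under the diagonal copy of $G$. The algebra $\bT$ acts on $\varepsilon$ by a character which reduces to the one defining $\frm_1$. So $\varepsilon(v)$ is a unit. By (N1) and (N2) there are central idempotents $e'\in\ov\bQ_\ell G'$ and $e\in\ov\bQ_\ell G$ with
\[
e'v=ve,
\]
which act on the Harish-Chandra induction of a character $\theta$ of the split torus by $1$ if $\theta=1$, and by $0$ otherwise.

We transport $v$ to the group algebra. Let $\Pi\subset G'\times G$ be a Sylow $\ell$-subgroup of $G$, embedded diagonally. In each orbit of $Y(0,0)$ that has a $\Pi$-fixed point, choose one such point $y_0$. Its stabilizer $H$ maps to $G$ with kernel a $p$-group, so $[H:\Pi]$ is prime to $\ell$. Define a bimodule map $r:\bZ_\ell[Y(0,0)]\to\bZ_\ell G'$ by
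\[
r(y_0)=[H:\Pi]^{-1}\sum_{(g',g)\in H/\Pi}g'g^{-1}
\]
on these orbits, and by zero on the others. Since $v$ is $\Pi$-invariant, $\varepsilon(r(v))\equiv\varepsilon(v)\bmod\ell$. Put
\[
i=b_{G'}\,b_G\,\lim_{n}r(v)^{n!}\in\bZ_\ell G'.
\]
This is an idempotent which commutes with $G$, and it satisfies
\begin{equation}\label{eq: i}
\varepsilon(i)=1,\qquad e'i=ie .
\end{equation}
Its image under $\Br:(\bZ_\ell G')^S\to kT'$ is a nonzero idempotent of the local ring $kT'b=kS$. Hence $\Br(i)=b_{T'}$.

We claim that $M=\bZ_\ell G'i$ is the required bimodule. This can be checked after extending scalars to $\La$, which we now do. Let $A=\La Gb$ and $A'=\La G'b$.

Let $Z$ be an $\ell$-permutation $(G,G_2)$-bimodule satisfying (A1) and (A2). Write $\La G'\otimes_{\La G}Z=\bigoplus_{g\in G'/G}g\otimes Z$. By Lemma \ref{lem: conj}(2), the cosets fixed by $Q\subset S$ are represented by elements centralizing $Q$. It follows that $M\otimes_AZ$ satisfies (A1) and (A2). It also follows that the Brauer quotient of $\La G'\otimes_{\La G} Z$ at $\De=\De(S,\varphi)$ is $kT'\otimes_{kT}Z(\De)$. Since $\Br(i)=b_{T'}$, the map $z\mapsto i\otimes z$ gives
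\begin{equation}\label{eq: tensor}
Z(\De)\cong(M\otimes_AZ)(\De).
\end{equation}

Now consider the two natural maps
\[
A\to iA'i,\qquad M\otimes_AiA'\to A'.
\]
All four bimodules are adapted. Conditions (A1) and (A2) follow from Lemma \ref{lem: conj}(2) and the previous paragraph, and (A3) follows from \eqref{eq: i}. Their Brauer quotients at $\De(S,\varphi)$ vanish unless $\varphi$ is conjugate to the inclusion. At the diagonal copy of $S$, both maps induce the identity of $kS$; for the second map we use \eqref{eq: tensor}. By Proposition \ref{prop: detect}, both maps are bijective modulo $\ell$, hence bijective. This proves Theorem \ref{thm: finite}.

\subsection{The principal summand}
Fix $n\geq 1$. In this subsection and the next, coefficients are in $\La_n=\La/\ell^n$.

The smooth representations of $\mG$ of depth zero form a direct factor of the category of all smooth representations. It has the projective generators $\cInd_{P_x^+}^\mG\La_n$; see \cite{Vi96,Da09}. Each double coset of $P_x$ and $P_y$ contributes to $\La_n[P_x^+\backslash\mG/P_y^+]$ the bimodule of a Harish-Chandra restriction followed by a Harish-Chandra induction. By Proposition \ref{prop: principal}, $b$ acts on it in the same way on both sides. So the objects $\cInd_{P_x}^\mG(\La_nG_xb)$ generate a direct factor, which we call $\Rep^{\pr}(\mG)$.

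\begin{lem}\label{lem: generate}
Let $N$ be large, and let $\Sigma$ be any set of representatives of $\ell^{-N}X/X$. Then $\pi\mapsto\bigoplus_{x\in\Sigma}\pi^{P_x^+}$ is an equivalence from $\Rep^{\pr}(\mG)$ to the category of modules over $\bigoplus_{x,y\in\Sigma}\mH(x,y)$.
\end{lem}
\begin{proof}
We must show that the functor kills no nonzero $\pi$. Choose $x$ with $\pi^{P_x^+}\ne0$, in a facet of maximal dimension. Then $\pi^{P_x^+}$ is a cuspidal module in the principal block of $G_x$.

Let $P$ be a proper parabolic subgroup of $G_x$. Sum the averaging idempotents of the unipotent radicals of all conjugates of $P$. The sum is central and kills $\pi^{P_x^+}$, so it is not a unit in the principal block. Hence its augmentation $[G_x:P]$ is divisible by $\ell$. As $q\equiv1 \bmod \ell$, so is the index of the corresponding Weyl groups.

A Sylow $\ell$-subgroup of the Weyl group of $G_x$ therefore lies in no proper parabolic subgroup. Its fixed locus in $X\otimes\bR$ is thus the affine span of the facet of $x$. Averaging over it shows that the facet meets $X[1/\ell]$. There are finitely many facets modulo $X$, so one $N$ works for all $\pi$.
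\end{proof}

Let $\mZ=\La[X]^W$ be the ring of class functions on $\wh\bfG$. The excursion operators at a Frobenius element \cite[Th\'eor\`eme 1.1]{GL17} give an action of $\mZ$ on the identity functor of $\Rep^{\pr}(\mG)$, such that $z\in\mZ$ acts on $I(\chi)$ by $z(\chi)$. Let $\frn_\nu\subset\mZ$ be the maximal ideal of $\nu$.

\begin{lem}\label{lem: Rep nu}
The objects of $\Rep_\nu(\mG)$ killed by $\ell^n$ are the objects of finite length in $\Rep^{\pr}(\mG)$ killed by a power of $\frn_\nu$.
\end{lem}
\begin{proof}
Let $I$ be an Iwahori subgroup. By \cite{Da09}, $\mI=\cInd_I^\mG k$ is isomorphic to $\Ind_{\bfB(F)}^\mG k[X]$. So every $I(\chi)$ lies in $\Rep^{\pr}(\mG)$, which gives one inclusion.

Conversely, let $\pi\in\Rep^{\pr}(\mG)$ be irreducible and killed by $\frn_\nu$. It is a quotient of the compact induction of a simple module in the principal block of some $G_x$. By Proposition \ref{prop: principal}, it is a subquotient of $\mI$. The spaces $\mI^{P_x^+}$ are finitely generated over $\mZ$. By the Artin--Rees lemma, $\pi$ is a subquotient of $\mI/\frn_\nu^j\mI$ for some $j$. This is a successive extension of the $I(w\nu)$.
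\end{proof}

Let $z_y\in\mH(y,y)$ be the element through which $z\in\mZ$ acts, and consider $\Br(z_y)\in\mH(y,y)(\De_1)=k[\ov T]$. Take an $S$-invariant function $\psi\in I(\chi)^{P_y^+}$ with $\psi(1)=1$. In the sum defining $(z_y\psi)(1)$, the terms not fixed by $S$ cancel modulo $\ell$. Hence
\begin{equation}\label{eq: centre}
\chi(\Br(z_y))=z(\chi)\quad\text{for all }\chi\in\Hom(X,k^\times).
\end{equation}
So $k[\ov T]$ is finite over $\mZ$, and its points above $\frn_\nu$ are the points of $W\nu$.

All of this applies to $\mG'$ as well. We write $\mZ'$ for the copy of $\mZ$ acting there.

\subsection{Equal characteristic}
Fix $\Sigma\ni0$ as in Lemma \ref{lem: generate}. Then $-a\Sigma$ is also a set of representatives of $\ell^{-N}X/X$. Put
\[
\mH'=\bigoplus_{x,y\in\Sigma}\mH'(x,y),\qquad \mA=\bigoplus_{x,y\in\Sigma}b\mA(x,-ay)b,\qquad \mH=\bigoplus_{x,y\in\Sigma}\mH(-ax,-ay).
\]
Thus $\mA$ is an $(\mH',\mH)$-bimodule with a commuting action of $\bT$.

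For $x\in\Sigma$, let $\bfG_x\subset\bfG$ be the reductive subgroup generated by $\bfT$ and the root subgroups with $\alpha(x)\in\bZ$. As $a$ is prime to $\ell$, these are also the roots with $\alpha(ax)\in\bZ$. Conjugation by $f^{-x}$ embeds $\bfG_x(\bF_q)$ in $\Ga\cap P'_x\cap P_{-ax}$. This identifies $G_{-ax}$ with the subgroup $\bfG_x(\bF_q)$ of $G'_x=\bfG_x(\bF_{q^a})$. The point $\delta_x=[1,1]\in Y(x,-ax)$ satisfies $g\delta_x=\delta_xg$ for $g\in\bfG_x(\bF_q)$.

Let $A_x$, $A'_x$ and $M_x\subset A_x'$ be the blocks and the bimodule of \S\ref{ss: finite} for the group $\bfG_x$. From now on we write
\[
A=\prod_{x}A_x\subset\mH,\qquad A'=\prod_{x}A'_x\subset\mH',\qquad M=\bigoplus_xM_x,\qquad \delta=\sum_x\delta_x.
\]

Let $\nu$ have order prime to $a$, and put $\nu'=\nu\circ\eta=\nu^{-a}$. Let $\wh\mH$ and $\wh\mH'$ be the base changes of $\mH$ and $\mH'$ to the completions of $\mZ$ at $\frn_\nu$ and of $\mZ'$ at $\frn_{\nu'}$. Let $t$ be the product, over all pairs $(x,-ay)$, of the operators given by Proposition \ref{prop: global} for $\Xi=\{\nu,\nu^{-1}\}$. Define the $(\wh\mH',\wh\mH)$-bimodule
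\[
\mB=\mA[1/t]\otimes_{\mZ'\otimes\mZ}(\mZ'\otimes\mZ)^\wedge ,
\]
where the completion is taken at $(\nu',\nu)$.

\begin{prop}\label{prop: invertible}
The following maps are bijective:
\[
M\otimes_A\wh\mH\to\mB,\quad m\otimes h\mapsto m\delta h,\qquad\qquad \wh\mH'\otimes_{A'}M\to\mB,\quad h\otimes m\mapsto hm\delta .
\]
\end{prop}
\begin{proof}
All terms are flat over $\La_n$, so we may assume $n=1$. We work with the components indexed by one pair in $\Sigma\times\Sigma$, and apply Proposition \ref{prop: detect}.

We first check that the three bimodules are adapted. For $M\otimes_A\mH$ and $\mH'\otimes_{A'}M$, conditions (A1) and (A2) follow from Lemma \ref{lem: fixed}, Lemma \ref{lem: conj}(2) and \S\ref{ss: finite}. For (A3), take the $\theta$-isotypic part of the lift of $\mH$ or $\mH'$ to $\La[1/\ell]$, for a Borel subgroup on one side. By the Bruhat decomposition, on the other side it is a direct summand of a sum of Harish-Chandra inductions of characters $w\theta$. So (A3) follows from (A3) for $M$. By Lemma \ref{lem: Brauer}(2), $M\otimes_A\wh\mH$ and $\wh\mH'\otimes_{A'}M$ are adapted.

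By the same lemma, $\mB$ is an $\ell$-permutation bimodule, and the identity of each indecomposable summand $Z$ factors through $t:\mA^m\to\mA^m$. Lift $Z$ and this factorization to $\La$. The composite is an automorphism. So the lift of $Z$ satisfies (A1) and (A2) by Lemma \ref{lem: fixed}, and its constituents are balanced by the choice of $t$. Hence $\mB$ is adapted.

It remains to compare Brauer quotients at $\De_w$. Let $k[\ov T]_\chi^\wedge$ denote the completion at a character $\chi$. By Lemma \ref{lem: Brauer}(2), Lemma \ref{lem: fixed}, \eqref{eq: tensor} and \eqref{eq: centre},
\[
(M\otimes_A\wh\mH)(\De_w)=\prod_{\chi\in W\nu}k[\ov T]^\wedge_\chi,\qquad
(\wh\mH'\otimes_{A'}M)(\De_w)=\prod_{\chi'\in W\nu'}k[\ov T']^\wedge_{\chi'} .
\]
On $\mA(\De_w)=k[\ov T]$ the ring $\mZ'$ acts through $\eta$, and $\chi\circ\eta\in W\nu'$ for $\chi\in W\nu$. By \eqref{eq: unit}, $t$ is already invertible at these points. Hence
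\[
\mB(\De_w)=\prod_{\chi\in W\nu}k[\ov T]^\wedge_\chi .
\]
By \eqref{eq: conv}, the first map of the proposition induces the identity, and the second induces $\eta$. Since $a$ is prime to $\ell$, the map $\eta:k[\ov T']\to k[\ov T]$ is \'etale. Since $a$ is prime to the order of $\nu$, the map $\chi\mapsto\chi^{-a}$ is a bijection $W\nu\to W\nu'$. So the second map is also bijective on Brauer quotients.
\end{proof}

By Theorem \ref{thm: finite}, $M$ is an invertible $(A',A)$-bimodule. The first isomorphism shows that $\mB$ is a finitely generated projective generator of the category of right $\wh\mH$-modules. The two isomorphisms together give
\[
\End_{\wh\mH}(\mB)=\Hom_A(M,\mB)=\Hom_A(M,\wh\mH'\otimes_{A'}M)=\wh\mH',
\]
and this identification is the left action. Therefore $\Phi=\mB\otimes_{\wh\mH}-$ is a Morita equivalence. As $A'$-modules we have $\Phi(V)\cong M\otimes_AV$. So $\Phi$ restricts to an equivalence between the modules of finite length over $\La$.

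Irreducible representations over $k$ are admissible \cite{Vi96}. By Lemmas \ref{lem: generate} and \ref{lem: Rep nu}, these modules are thus the objects killed by $\ell^n$ in $\Rep_\nu(\mG)$ and in $\Rep_{\nu'}(\mG')$. The construction is compatible with change of $n$. We obtain an equivalence $\Phi:\Rep_\nu(\mG)\cong\Rep_{\nu^{-a}}(\mG')$, with natural isomorphisms
\begin{equation}\label{eq: types}
\Phi(\pi)^{P_x'^+}\cong M_x\otimes_{A_x}\pi^{P_{-ax}^+}\qquad(x\in\Sigma).
\end{equation}

If $\nu=1$, the functional $\varepsilon \bmod \ell$ extends to $\mB$ and gives a surjection from $\Phi(k)$ to the trivial representation $k$. As $\Phi(k)$ is irreducible, this is an isomorphism. Finally, an automorphism of $\bfG$ acting by inversion on $\bfT$ identifies $\Rep_{\nu^{-a}}(\mG')$ with $\Rep_{\nu^a}(\mG')$. This proves the equivalence of Theorem \ref{thm: main} in equal characteristic.

\subsection{General local fields}\label{ss: general}
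We need the counterpart for Hecke algebras of the theorem of \cite{YZ25}, which is due to Ganapathy \cite{Ga15}. For two local fields with the same residue field, the Hecke algebras of the first congruence subgroups of the Iwahori subgroups are isomorphic. The isomorphism matches the standard bases of double cosets, so it is defined over $\bZ[1/p]$.

For $x,y$ in the closure of the standard alcove, it identifies the bimodules $\mH(x,y)$ and their products. Hence it identifies the categories $\Rep^{\pr}$. It also matches the representations $\cInd_I^\mG k$, together with the action of the Bernstein subalgebra $k[X]$. So it matches the representations $I(\chi)$, and the trivial representations. Thus $\Rep_\nu(\bfG(F))$ depends only on the residue field of $F$, and the first assertion of Theorem \ref{thm: main} follows from the case of equal characteristic.

For the last assertion, suppose that $p^{m_1}-1$ and $p^{m_2}-1$ have the same positive $\ell$-adic valuation. Then $m_1$ and $m_2$ have the same $\ell$-adic valuation. So the compositum of $\bF_{p^{m_1}}$ and $\bF_{p^{m_2}}$ has degree prime to $\ell$ over each of them, and we apply the first assertion twice.

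\end{document}
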